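\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Type 2 cones and negative curvature]{Type 2 cones and the optimal form of the Gao--Yau--Lohkamp theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every manifold of dimension $n\geq3$ carries a complete metric of negative scalar curvature whose Schouten tensor and curvature operator are both less than $\ep$ times the absolute value of the scalar curvature. Hence admissible metrics exist on all manifolds for every cone of type 2. We show that these are exactly the cones that allow a compactly supported deformation of Euclidean space. As applications, we find the best pointwise pinching constants for negative Ricci curvature on arbitrary manifolds of dimensions three and four, namely $1/2$ and $1/3$, and we determine which closed orientable three-manifolds satisfy any given open convex cone condition on the curvature. The construction uses an Eisenstein series on a hyperbolic link complement.
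\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout the paper $n\geq3$, and $\Gamma\subsetneq\R^n$ is an open convex cone with vertex at the origin, invariant under permutations and containing $\vec{\bf1}=(1,\cdots,1)$. In the terminology of \cite{CNS}, $\Gamma$ is of \emph{type 2} if
\begin{equation}\label{type2}
(0,\cdots,0,1)\in\Gamma,
\end{equation}
and of \emph{type 1} otherwise. All manifolds are smooth, connected and without boundary unless stated otherwise.

For a Riemannian metric $g$, let $Ric_g$ and $R_g$ be the Ricci and scalar curvatures. Let $\Rm_g$ be the curvature operator, normalized to be the identity on the unit sphere. The Schouten and Einstein tensors are
\[
A_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}\,g\Big),\qquad G_g=Ric_g-\frac{R_g}2\,g .
\]

\begin{definition}
A metric $g$ is \emph{$\Gamma$-admissible} if the eigenvalues $\lambda(-g^{-1}A_g)$ lie in $\Gamma$ at every point.
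\end{definition}

Admissibility is the ellipticity condition for the prescribed curvature equation
\begin{equation}\label{main-equ}
f(\lambda(-g^{-1}A_g))=\psi
\end{equation}
in a conformal class, where $f$ is a concave symmetric function on $\Gamma$. Gursky--Viaclovsky \cite{GV} solved an important family of such equations on closed manifolds. Yuan \cite{Yuan} identified \eqref{type2} as the condition for uniform ellipticity, and under this condition solved \eqref{main-equ} on closed and on complete noncompact manifolds. These theorems start from a metric which is admissible, or weakly so. It remains to know which manifolds have such a metric.

For the cone of negative Ricci curvature the answer is famous. Gao--Yau \cite{GY} proved that every closed three-manifold has a metric with $Ric<0$; Brooks \cite{Brooks} gave another construction. Lohkamp \cite{Loh1,Loh2} extended this to all dimensions $n\geq 3$ and proved that such metrics are dense. On compact manifolds with nonempty boundary, admissible metrics exist whenever $(1,\cdots,1,-1)\in\bar\Gamma$; see Yuan \cite{Yuan} and Duncan--Nguyen \cite{DN}. In the opposite direction, obstructions for cones of type 1 were found by Yuan \cite[Section 2]{Yuan} in dimension three, and by Fang--Gursky \cite{FG} within given conformal classes. For general cones of type 2, we know of no earlier construction on arbitrary closed manifolds.

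In this paper we show that no cone of type 2 has a topological obstruction.

\subsection{Almost nonpositive curvature on every manifold}
Our main result controls the Schouten tensor and the full curvature operator at the same time.

\begin{theorem}\label{thm-main}
Given $n\geq3$ and $\ep>0$, there is a constant $\Lambda$ such that every $n$-manifold $M$ carries a smooth complete metric $g$ with $-\Lambda\leq R_g\leq-1$ and
\begin{equation}\label{main-ineq}
A_g<\ep|R_g|\,g,\qquad \Rm_g<\ep|R_g|\,\Id .
\end{equation}
If $M$ is closed, the distance function of any Riemannian metric on $M$ is a uniform limit of distance functions of metrics that have negative scalar curvature and satisfy \eqref{main-ineq}.
\end{theorem}

The first inequality says that for each $\tau<1$ every manifold has a complete metric with
\[
Ric_g<\frac{\tau}{2(n-1)}R_g\,g .
\]
The case $\tau=0$ is the theorem of Gao--Yau and Lohkamp. The range $\tau<1$ is the one treated in \cite{GV}. The endpoint $\tau=1$ fails in dimensions three and four, by Proposition \ref{prop-obstruction} below.

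The second inequality implies that all sectional curvatures are less than $\ep|R_g|$. Gursky--Streets--Warren \cite{GSW} obtained such metrics on the interior of compact three-manifolds with nonempty boundary. Theorem \ref{thm-main} gives them on all manifolds, including spheres and tori.

The metrics are built from a compactly supported deformation of Euclidean space. The next theorem says that \eqref{type2} is exactly what such a deformation requires.

\begin{theorem}\label{thm-dichotomy}
The following statements are equivalent.
\begin{enumerate}
\item $\Gamma$ is of type 2.
\item There is a nonflat smooth metric $g$ on $\R^n$, Euclidean outside a compact set, with $\lambda(-g^{-1}A_g)\in\bar\Gamma$ everywhere.
\end{enumerate}
When they hold, every $n$-manifold has a complete $\Gamma$-admissible metric. If $n=3$, they hold as soon as $S^3$ has a $\Gamma$-admissible metric.
\end{theorem}

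\subsection{Optimal pinching, and curvature cones in dimension three}
Let $\rho_1\leq\cdots\leq\rho_n$ be the eigenvalues of $-Ric_g$. We say that $g$ has \emph{pointwise $\delta$-pinched negative Ricci curvature} if $\rho_1\geq\delta\rho_n>0$ at each point.

\begin{theorem}\label{thm-pinching}
For every $0<\delta<\frac1{n-1}$, every $n$-manifold has a complete metric with pointwise $\delta$-pinched negative Ricci curvature. For $n=3$ and $n=4$ this is false when $\delta=\frac1{n-1}$.
\end{theorem}

In dimension three we obtain a complete list of the classes of manifolds defined by convex, scale invariant curvature conditions.

\begin{theorem}\label{thm-three}
Let $C$ be a nonempty, proper, open, convex, $O(3)$-invariant cone of algebraic curvature operators on $\R^3$. The closed orientable three-manifolds which have a metric with curvature in $C$ form one of the following four classes:
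\begin{enumerate}
\item the spherical space forms;
\item the connected sums of spherical space forms and copies of $S^1\times S^2$;
\item the hyperbolic manifolds;
\item all closed orientable three-manifolds.
\end{enumerate}
If $-\Id\in C$, then case $(3)$ occurs when every element of $C$ has negative sectional curvature, and case $(4)$ occurs otherwise.
\end{theorem}

Cases (1)--(3) follow from known results of Hamilton, Perelman and Hoelzel. The new assertion is that there is no class between (3) and (4).

\subsection{Prescribed problems}
Combining Theorem \ref{thm-main} with the existence theory of \cite{Yuan}, we solve \eqref{main-equ} with no hypothesis on the manifold.

\begin{theorem}\label{thm-prescribed}
Let $\Gamma$ be of type 2. Let $f\in C^\infty(\Gamma)\cap C^0(\bar\Gamma)$ be symmetric, concave, homogeneous of degree one, positive in $\Gamma$ and zero on $\partial\Gamma$. For every $n$-manifold $M$ and every smooth, positive, bounded function $\psi$ on $M$, there is a smooth complete $\Gamma$-admissible metric satisfying \eqref{main-equ}.
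\end{theorem}

\begin{remark}
We do not claim that $\frac1{n-1}$ is optimal in Theorem \ref{thm-pinching} when $n\geq5$. For $n\geq4$ we do not decide which cones of type 1 are realized on all closed manifolds; Theorem \ref{thm-dichotomy} only shows that they cannot be reached by compactly supported deformations of a flat metric.
\end{remark}

Let us describe the method. Distributing copies of a local deformation over a fine net, and spreading their curvature by a conformal factor, is Lohkamp's idea \cite{Loh1}. The difficulty is to find the local deformation. One cannot pass from one dimension to the next by taking products, since these leave the narrow cones: already $\mathbb H^3\times\R$ has $\lambda(-g^{-1}A_g)=\frac12(1,1,1,-1)$. We work instead on the conformally flat manifold $X\times S^{n-3}$, where $X$ is a hyperbolic link complement. A sum of high powers of flat conformal factors is admissible for any given cone of type 2, and an Eisenstein series of $X$ is such a sum. This is in the spirit of Nayatani's metrics \cite{Nay}, which are defined by Patterson--Sullivan measures. The resulting metric is asymptotically Euclidean in one cusp. We close the other cusps, along slopes of any length, by moving slowly through a family of self-similar warped products. Warped product fillings were used for related purposes in \cite{GT,Brooks}.

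The paper is organized as follows. Section \ref{sec-obstruction} contains the obstructions. In Section \ref{sec-conformal} we prove two lemmas on sums of conformal factors. In Section \ref{sec-cusps} we close the cusps. In Section \ref{sec-Eisenstein} we construct the deformation of Euclidean space. The theorems are proved in Section \ref{sec-proofs}.

\section{Optimality via geometric and topological obstructions}\label{sec-obstruction}

Averaging over permutations shows that $\sum\lambda_i>0$ on $\Gamma$, since otherwise $\Gamma$ would contain the origin. For $\ep>0$ put
\[
\Gamma_n^\ep=\Big\{\lambda\in\R^n:\ \lambda_i+\ep\sum_{j}\lambda_j>0\ \text{ for all } i\Big\}.
\]
The second part of the next lemma is in \cite[Section 2]{Yuan}.

\begin{lemma}\label{lem-cones}
If $\Gamma$ is of type 2, then $\overline{\Gamma_n^\ep}\setminus\{0\}\subset\Gamma$ for some $\ep>0$. If $\Gamma$ is of type 1, then $\lambda(-g^{-1}A_g)\in\Gamma$ implies $G_g>0$.
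\end{lemma}

\begin{proof}
A cone of type 2 contains the compact simplex $\{\lambda_i\geq0,\ \sum\lambda_i=1\}$, and therefore a neighborhood of it. This gives the first statement.

The eigenvalues of $G_g$ are $(n-2)\sum_{j\neq i}\lambda_j$, where $\lambda=\lambda(-g^{-1}A_g)$. Suppose $\lambda\in\Gamma$ and $\sum_{j<n}\lambda_j\leq0$. Averaging the first $n-1$ entries gives $(-c,\cdots,-c,\lambda_n)\in\Gamma$ with $c\geq0$ and $\lambda_n>0$. Adding $c\vec{\bf1}$ shows that $\Gamma$ is of type 2.
\end{proof}

\begin{proposition}\label{prop-rigid}
Let $g$ be a smooth metric on $\R^n$ which is Euclidean outside a compact set. If $G_g\geq0$, then $g$ is flat.
\end{proposition}

\begin{proof}
Choose $\ell$ so that $g$ is Euclidean near $\{|x|\geq\ell\}$. Put $r=|x|$ outside $B_\ell$ and $r=\ell-\operatorname{dist}_g(\cdot,\partial B_\ell)$ inside. The function $r$ is locally semiconvex. It is smooth off the cut locus of $\partial B_\ell$, which is a closed null set.

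Suppose $g$ is not flat, and let $r_*$ be the maximum of $r$ on the support of the curvature. A minimizing geodesic going inward from $\partial B_\ell$ lies in the flat region while $r>r_*$. Along this part the principal curvatures of the level sets equal $1/r$. If $r_*\leq0$, such a geodesic has a focal point when it reaches $r=0$, so $r\geq0$ everywhere. Then $r\equiv0$ on the nonempty open set where the curvature is nonzero, which is impossible. Hence $r_*>0$.

By the Riccati equation and the boundedness of the curvature, there are $r_1\in(0,r_*)$ and $c>0$ such that
\[
\nabla^2r\geq c\,(g-dr\otimes dr)
\]
at the smooth points of $r$ in $\{r_1<r<\ell\}$. Let $\varphi=(r-r_1)_+^3$. It is locally semiconvex, so the singular part of its distributional Hessian is nonnegative. The absolutely continuous part is nonnegative, and is positive definite almost everywhere in $\{r_1<r<\ell\}$.

Since $G_g$ is divergence free and compactly supported, $\int\langle G_g,\nabla^2\varphi\rangle=0$. As $G_g\geq0$, it follows that $G_g=0$ on $\{r>r_1\}$. On this connected open set $g$ is Ricci flat, hence real analytic in harmonic coordinates \cite{DK}. It is flat near infinity, so it is flat on the whole set. This contradicts $r_1<r_*$.
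\end{proof}

The topological obstructions are classical.

\begin{proposition}\label{prop-obstruction}
Let a closed $n$-manifold $M$ have pointwise $\frac1{n-1}$-pinched negative Ricci curvature; this holds, for example, if $A_g<0$. If $n=3$, then $M$ is aspherical. If $n=4$, then $\chi(M)\geq0$.
\end{proposition}

\begin{proof}
The eigenvalues of $-Ric_g$ are
\begin{equation}\label{ricci-eigen}
\rho_i=(n-2)\lambda_i+\sum_j\lambda_j,\qquad\lambda=\lambda(-g^{-1}A_g).
\end{equation}
So $A_g<0$ implies the pinching condition.

If $n=3$, the sectional curvature of the plane with unit normal $\nu$ is $-G_g(\nu,\nu)$. The least eigenvalue of $G_g$ is $\frac12(\rho_1+\rho_2-\rho_3)\geq0$, so the Cartan--Hadamard theorem applies.

If $n=4$, the convex function $\sqrt3\,|\rho|-\sum\rho_i$ is nonpositive at the vertices of the cube $[1,3]^4$, and hence on the cube. So $|Ric_g|^2\leq R_g^2/3$, and
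\[
8\pi^2\chi(M)=\int_M\Big(\frac14|W_g|^2+\frac12\Big(\frac{R_g^2}3-|Ric_g|^2\Big)\Big)\,dv_g\geq0 .\qedhere
\]
\end{proof}

\section{Superposition of conformal factors}\label{sec-conformal}

For $\ep>0$, let $\K_\ep$ be the set of algebraic curvature operators on $\R^n$ satisfying
\[
A+\ep R\,g<0,\qquad \Rm+\ep R\,\Id<0 .
\]
It is an open, convex, $O(n)$-invariant cone. Taking a trace shows that $R<0$ on $\K_\ep$, so these are the inequalities \eqref{main-ineq}. We say that a metric is \emph{$\ep$-negative} at a point if its curvature there lies in $\K_\ep$. Let
\[
\K_0=\{\Rm\neq0:\ A\leq0,\ \Rm\leq0\}.
\]
Then $\K_0\subset\K_\ep$ for all $\ep>0$.

For a symmetric tensor $S$ with eigenvalues $s_i$ and orthonormal eigenvectors $e_i$, let $S\wedge g$ be the curvature operator with eigenvalue $s_i+s_j$ on $e_i\wedge e_j$. The operator $-S\wedge g$ has Schouten tensor $-S$ and scalar curvature $-2(n-1)\tr S$. Therefore
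\begin{equation}\label{wedge}
\lambda(S)\in\Gamma_n^\ep\quad\Longrightarrow\quad-S\wedge g\in\K_\ep .
\end{equation}
For $g_u=e^{2u}g$ we have
\begin{equation}\label{conformal}
e^{2u}\Rm_{g_u}=\Rm_g-U[u]\wedge g,\qquad U[u]=\nabla^2u+\frac12|\nabla u|^2g-du\otimes du .
\end{equation}

\begin{lemma}\label{lem-sum}
Let $N\geq n+1/\ep$. Let $\{u_j\}$ be a countable family of smooth functions on $(M,g)$ such that each $e^{2u_j}g$ is flat. Assume that $|\nabla u_j|$ and $|\nabla^2u_j|$ are locally bounded uniformly in $j$, and that $v=\sum_je^{Nu_j}$ converges locally uniformly. Then $v^{2/N}g$ is $\ep$-negative at each point where the $du_j$ are not all equal.
\end{lemma}

\begin{proof}
The series may be differentiated twice. Put $u=\frac1N\log v$, $\theta_j=e^{Nu_j}/v$, and
\[
Q=\sum_j\theta_j(du_j-du)\otimes(du_j-du)\geq0 .
\]
Then
\[
du=\sum\theta_jdu_j,\quad \nabla^2u=\sum\theta_j\nabla^2u_j+NQ,\quad \sum\theta_jdu_j\otimes du_j=du\otimes du+Q .
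\]
Hence
\[
U[u]=\sum_j\theta_jU[u_j]+S,\qquad S=(N+1)Q-\frac12(\tr Q)\,g .
\]
Flatness gives $U[u_j]\wedge g=\Rm_g$, so $e^{2u}\Rm_{g_u}=-S\wedge g$. Now $S\geq-\frac12(\tr Q)g$ and $\tr S=(N+1-\frac n2)\tr Q$. If $Q\neq0$, then $\lambda(S)\in\Gamma_n^\ep$, and \eqref{wedge} applies.
\end{proof}

We also need conformal factors with compact support. Fix a smooth nondecreasing function $h:[0,1)\to[0,\infty)$ with $h=0$ on $[0,\frac12]$ and $h(t)=1/(1-t)$ near $t=1$. For $b,L>0$ define a smooth function on $(0,\infty)$ by
\[
\Psi_{b,L}(s)=s^{-b}e^{-h(s/L)}\quad(s<L),\qquad\Psi_{b,L}(s)=0\quad(s\geq L).
\]

\begin{definition}
A \emph{tail of exponent $b$} on an open subset of a flat manifold is a function $c\,\Psi_{b,L}(\varsigma)$. Here $c,L>0$, and $\varsigma$ is a smooth positive function with
\begin{equation}\label{tail-cond}
d\varsigma\neq0,\qquad\varsigma\,\|\nabla^2\varsigma\|\leq2|\nabla\varsigma|^2,
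\end{equation}
where $\|\cdot\|$ is the operator norm.
\end{definition}

Condition \eqref{tail-cond} is unchanged when the metric is multiplied by a constant. It holds, with $1$ in place of $2$, for the distance to an affine subspace.

\begin{lemma}\label{lem-tail}
There is $b_0(n,\ep)$ with the following property. Let $g$ be flat, let $N\geq1$, and let $\phi$ be a finite sum of tails of exponent $b\geq b_0$. Then $(1+\phi)^{2/N}g$ is $\ep$-negative wherever $0<\phi\leq\frac14$. It has zero curvature wherever $\phi=0$.
\end{lemma}

\begin{proof}
A tail vanishes to infinite order at its zeros. This proves the last statement, and allows us to discard the tails that vanish at the point considered. Write $\phi=\sum\phi_j$ and $u=\frac1N\log(1+\phi)$. By the Cauchy--Schwarz inequality, $d\phi\otimes d\phi\leq\phi\sum\phi_j^{-1}d\phi_j\otimes d\phi_j$. So
\begin{equation}\label{tail-lower}
N(1+\phi)U[u]\geq\nabla^2\phi-2\,d\phi\otimes d\phi\geq\sum_j\Big(\nabla^2\phi_j-\frac{d\phi_j\otimes d\phi_j}{2\phi_j}\Big).
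\end{equation}
Consider one term $\phi_j=c\,\Psi_{b,L}(\varsigma)$. Put $t=\varsigma/L$, $F=b+th'(t)\geq b$ and $e=d\varsigma/|\nabla\varsigma|$. Since $h''=2(h')^{3/2}$ near $t=1$, we have $|tF'|\leq CF^{3/2}$ for $b\geq1$, with $C$ depending only on $h$. Also
\[
d\phi_j=-\phi_jF\,\frac{d\varsigma}\varsigma,\qquad
\nabla^2\phi_j=\frac{\phi_j}{\varsigma^2}\Big((F^2+F-tF')\,d\varsigma\otimes d\varsigma-F\varsigma\nabla^2\varsigma\Big).
\]
By \eqref{tail-cond}, the $j$-th term on the right of \eqref{tail-lower} equals
\begin{equation}\label{tail-size}
\frac{\phi_jF^2|\nabla\varsigma|^2}{\varsigma^2}\Big(\frac12\,e\otimes e+O(b^{-1/2})\Big).
\end{equation}
For large $b$ its eigenvalues lie in $\Gamma_n^\ep$. The set of symmetric tensors with eigenvalues in $\Gamma_n^\ep$ is a convex cone, and is stable under adding nonnegative tensors. So $\lambda(U[u])\in\Gamma_n^\ep$, and \eqref{wedge} and \eqref{conformal} finish the proof.
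\end{proof}

\section{Closing the cusps}\label{sec-cusps}

Put $q=n-3$, and let $g_S$ be the round metric of the unit sphere $S^q$. When $n=3$, the sphere $S^0$ consists of two points. For a flat two-torus $(T,g_T)$ we call
\begin{equation}\label{neck}
g_*=dr^2+r^2g_S+r^4g_T\qquad\text{on }(0,r_0]\times S^q\times T
\end{equation}
a \emph{neck}. The aim of this section is to close it in two different ways.

\begin{proposition}\label{prop-close}
Let $\ep>0$. Each of the following manifolds has a smooth $\ep$-negative metric that agrees with $g_*$ near the boundary $\{r_0\}\times S^q\times T$:
\begin{enumerate}
\item $D^{q+1}\times T$;
\item $S^q\times V$, where $V$ is a solid torus with $\partial V=T$ whose meridian is any prescribed primitive class in $H_1(T;\mathbb Z)$.
\end{enumerate}
\end{proposition}

In all metrics of this section the curvature operator is diagonal with respect to an orthonormal frame. So $\Rm\leq0$ can be checked on coordinate planes. If $\rho_i$ are the eigenvalues of $-Ric$, up to a common positive factor, then $A\leq0$ is equivalent to
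\begin{equation}\label{A-cond}
2(n-1)\rho_i\geq\sum_j\rho_j\quad\text{for all } i .
\end{equation}

\subsection{Caps}
Fix a smooth cutoff function $0\leq\chi\leq1$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac34,\infty)$.

\begin{lemma}\label{lem-cap}
Let $k,l\geq1$, $k+l=n$ and $\kappa\geq0$. On $\R^k\times\R^l$ the metric
\[
|dy|^2+(\kappa^2+|y|^2)^2|dz|^2
\]
has curvature in $\K_0$ wherever $\kappa^2+|y|^2>0$. Consequently, for each $\ep>0$ there is $\kappa>0$ such that
\begin{equation}\label{cap}
|dy|^2+\big(\kappa^2\chi(|y|)+|y|^2\big)^2|dz|^2
\end{equation}
is $\ep$-negative on $\{|y|\leq1\}$.
\end{lemma}

\begin{proof}
Put $c=\kappa^2+|y|^2$ and $\vartheta=|y|^2/c\in[0,1]$. The sectional curvatures of horizontal, mixed and vertical planes are $0$, $-2/c$ and $-4\vartheta/c$. So $\Rm\leq0$ and $\Rm\neq0$. The eigenvalues of $-c\,Ric$ are $2l$ in the horizontal directions and $2k+4(l-1)\vartheta$ in the vertical directions. Their sum is $4kl+4l(l-1)\vartheta$. This is at most $4l(n-1)$, and also at most $4k(n-1)+8(n-1)(l-1)\vartheta$. So \eqref{A-cond} holds.

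On $\{\frac12\leq|y|\leq1\}$, the metric \eqref{cap} converges in $C^2$ to the metric with $\kappa=0$ as $\kappa\to0$. This gives the last statement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-close}\,(1)]
After rescaling the neck and $g_T$, we may take $r_0=1$. Now use \eqref{cap} with $k=q+1$ and $l=2$.
\end{proof}

\subsection{A family of self-similar metrics}
For part (2), choose linear coordinates $(\theta,z)$ on the universal cover of $T$ such that $g_T=\ell^2d\theta^2+dz^2$ and the meridian is $(2\pi,0)$. The lattice is then generated by $(2\pi,0)$ and some $(\theta_0,z_0)$ with $z_0>0$. Consider
\begin{equation}\label{warped}
g=dr^2+r^2\big(e^{2\alpha_1}d\theta^2+e^{2\alpha_2}dz^2+e^{2\alpha_3}g_S\big),\qquad\alpha_i=\alpha_i(r).
\end{equation}
These metrics descend to $T$. A dot denotes $r\frac{d}{dr}$. Put
\[
p_i=\dot\alpha_i,\qquad\omega=e^{-2\alpha_3}.
\]
When $q=0$, the quantities $\alpha_3$, $p_3$ and $\omega$ are omitted.

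Index the $n-1$ directions tangent to the level sets of $r$ by $i,j$, so that $p_3$ is repeated $q$ times. Let the index $0$ denote $\partial_r$. The sectional curvatures are given by
\begin{equation}\label{sectional}
-r^2K_{0i}=p_i(1+p_i)+\dot p_i,\qquad-r^2K_{ij}=(1+p_i)(1+p_j)-\omega_{ij},
\end{equation}
where $\omega_{ij}=\omega$ if both directions are tangent to $S^q$, and $\omega_{ij}=0$ otherwise. Let $\mathcal P(p,\omega)$ be the operator $r^2\Rm$ obtained by putting $\dot p=0$ in \eqref{sectional}. The neck has $p=(1,1,0)$ and $\omega=1$.

We define a compact set $\mathcal G$ of parameters. If $q\geq1$, let $\xi(\omega)\geq1$ be given for $\omega\in[0,1]$ by
\[
2\xi(\omega)^2=q+1-(q-1)\omega ,
\]
and let $\mathcal G=\mathcal G_1\cup\mathcal G_2$, where
\begin{align*}
\mathcal G_1&=\{p=(\xi(\omega),\xi(\omega),0),\ \ 0\leq\omega\leq1\},\\
\mathcal G_2&=\{\omega=0,\ \ p_i\geq0,\ \ p_1p_3=0,\ \ p_1^2+p_2^2+qp_3^2=q+1\}.
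\end{align*}
The set $\mathcal G_2$ consists of two arcs meeting at $p^*=(0,\sqrt{q+1},0)$. The arc $\{p_3=0\}$ contains the end $\omega=0$ of $\mathcal G_1$. The arc $\{p_1=0\}$ contains $(0,1,1)$.

If $q=0$, let $\mathcal G$ be the polygonal path from $(1,1)$ to $(1,2)$ to $p^*=(0,1)$.

\begin{lemma}\label{lem-family}
The operator $\mathcal P$ lies in $\K_0$ at every point of $\mathcal G$.
\end{lemma}

\begin{proof}
On $\mathcal G$ we have $p_i\geq0$, $p_2>0$ or $p_3>0$, and $\omega\leq1$. So $\mathcal P\leq0$ and $\mathcal P\neq0$. It remains to check \eqref{A-cond}.

Let $q\geq1$. Put $P=\sum p_i$ and $|p|^2=\sum p_i^2$, counted with multiplicity. The eigenvalues of minus the Ricci tensor of $\mathcal P$ are
\[
\rho_0=|p|^2+P,\qquad\rho_i=(1+p_i)(q+1+P)-
\begin{cases}(q-1)\omega&\text{in the directions of }S^q,\\0&\text{otherwise.}\end{cases}
\]

On $\mathcal G_1$ these are $\rho_0=2\xi(1+\xi)$, with multiplicity $q+1$, and $(1+\xi)(q+1+2\xi)\geq\rho_0$, with multiplicity two. So \eqref{A-cond} reads
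\[
(q+3)\,2\xi(1+\xi)\geq2(1+\xi)(q+1+2\xi).
\]
This is equivalent to $\xi\geq1$.

On $\mathcal G_2$ we have $\rho_0=q+1+P$ and $\rho_i=(1+p_i)\rho_0\geq\rho_0$. The sum of all eigenvalues is $(q+3+P)\rho_0$, so \eqref{A-cond} reads $P\leq q+1$. At most $q+1$ of the $q+2$ numbers $p_i$ are nonzero, and $|p|^2=q+1$. The Cauchy--Schwarz inequality gives $P\leq q+1$.

Let $q=0$. In dimension three, $A\leq0$ means that the numbers $-K_{01},-K_{02},-K_{12}$ satisfy the triangle inequalities. On the first segment they are proportional to $(2,\,t(t-1),\,2t)$ with $2\leq t\leq3$. On the second they are proportional to $(t(t-1),\,t(t+1),\,t(t+1))$ with $1\leq t\leq2$. In both cases the triangle inequalities hold.
\end{proof}

\subsection{Filling along an arbitrary slope}

\begin{proof}[Proof of Proposition \ref{prop-close}\,(2)]
By Lemma \ref{lem-family} and compactness, there is $\sigma>0$ such that \eqref{warped} is $\ep$-negative wherever
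\begin{equation}\label{slow}
\operatorname{dist}\big((p,\omega),\mathcal G\big)\leq\sigma,\qquad|\dot p|\leq\sigma .
\end{equation}
We start from the neck near $r=r_0$ and continue the functions $\alpha_i$ as $r$ decreases, keeping \eqref{slow}. Each step takes a finite interval of $\log r$, which may be as long as we wish. At the ends of each step the $p_i$ are locally constant, so the pieces join smoothly.

\smallskip
\noindent\emph{Step 1. Reaching $p^*$.} If $q=0$, move $p$ slowly along $\mathcal G$ from $(1,1)$ to $p^*$, pausing at the corner.

If $q\geq1$, let $\alpha_3$ increase from $0$ to a large constant, and put $p_1=p_2=\xi(e^{-2\alpha_3})$. If this is done slowly enough, then $p_3$ and $\dot p$ are as small as we like, so \eqref{slow} holds. Now $\omega$ is much smaller than $\sigma$. Keep $\alpha_3$ fixed. Move $(p_1,p_2)$ slowly to $(\xi(0),\xi(0))$, and then along the arc $\{p_3=0\}$ of $\mathcal G_2$ to $p^*$.

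\smallskip
\noindent\emph{Step 2. Adjusting the lengths.} Keep $p_2=\sqrt{q+1}$. At $p^*$ we have $p_1=p_3=0$. So \eqref{slow} is preserved if $\alpha_1$ and $\alpha_3$ vary with sufficiently small first and second derivatives in $\log r$, and $\omega$ does not increase. In this way bring $\alpha_1$ to the value $0$. If $q\geq1$, also raise $\alpha_3$ to a large value $B$, to be chosen below.

\smallskip
\noindent\emph{Step 3. Reaching $(0,1,1)$.} This step is needed only if $q\geq1$. Move $p$ slowly along the arc $\{p_1=0\}$ of $\mathcal G_2$ from $p^*$ to $(0,1,1)$. During this step $\alpha_1\equiv0$, and $\alpha_3$ decreases by an amount independent of $B$. So \eqref{slow} holds if $B$ is large.

\smallskip
\noindent\emph{Step 4. The core.} We have arrived at a radius $r_1>0$ near which $\alpha_1=0$ and $p_2=p_3=1$. Rescale so that $r_1=1$. Near $r=1$ the metric is
\[
dr^2+r^2d\theta^2+r^4\gamma,\qquad\gamma=c_1^2dz^2+c_2^2g_S,
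\]
where $c_1,c_2$ are constants and $c_2\to\infty$ as $B\to\infty$. For $0\leq r\leq1$ use
\[
dr^2+r^2d\theta^2+\big(\kappa^2\chi(r)+r^2\big)^2\gamma,
\]
with $\kappa$ given by Lemma \ref{lem-cap} for $k=2$ and $l=n-2$. Since $\theta$ has period $2\pi$, this is a smooth metric on $D^2\times\R\times S^q$. It is invariant under $(\theta,z)\mapsto(\theta+\theta_0,z+z_0)$, and the quotient is the product of $S^q$ with a solid torus having the prescribed meridian.

The curvature differs from that of \eqref{cap} only through the curvature of $\gamma$. The difference is $O(c_2^{-2})$, with a constant depending only on $n$ and $\kappa$. So the metric is $\ep$-negative if $B$ is large.
\end{proof}

\section{Construction of admissible metrics via Eisenstein series}\label{sec-Eisenstein}

From now on $g_E$ denotes the Euclidean metric.

\subsection{A periodic deformation of Euclidean space}
Let $X$ be the complement of the three-component chain link in $S^3$, known as the magic manifold. It has a complete hyperbolic metric $g_X$ of finite volume, and any two components of the link form a Hopf link; see \cite{MP}. Thus $X$ has three cusps $C_0,C_1,C_2$. If we truncate them and fill $C_2$ along its meridian, we obtain $T^2\times[0,1]$.

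Write $X=\Pi\backslash\mathbb H^3$. Each cusp has coordinates $(x,s)$, with $x$ in a flat torus and $s$ large, in which $g_X=s^{-2}(|dx|^2+ds^2)$. Place $C_0$ at infinity in the upper half-space. Its stabilizer $\Pi_0$ acts by translations through a lattice $\mathcal L\subset\R^2$. The Eisenstein series of $C_0$ is
\[
E=\sum_{\gamma\in\Pi_0\backslash\Pi}(s\circ\gamma)^N .
\]
We use the following classical facts; see \cite[Chapter 3]{EGM}. For $N>2$ the series converges locally uniformly to a smooth positive function on $X$. In the cusp $C_j$ its Fourier expansion gives
\begin{equation}\label{Fourier}
E=\delta_{0j}\,s^N+c_j\,s^{2-N}+O(e^{-cs})\qquad(s\to\infty),
\end{equation}
with constants $c_j>0$ and $c>0$. The derivatives of the remainder also decay exponentially.

\begin{proposition}\label{prop-periodic}
Let $\ep>0$. For all sufficiently large $N$, put $b=2N-2$. There are $L>0$ and a smooth metric $g_P$ on $\R^2\times\R^{n-2}$, with coordinates $(x,y)$, such that:
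\begin{enumerate}
\item $g_P$ is $\mathcal L$-periodic in $x$, and is $\ep$-negative on $\{|y|<L\}$;
\item on $\{|y|\geq L/2\}$ we have $g_P=\big(1+c_0\Psi_{b,L}(|y|)\big)^{2/N}g_E$ and $c_0\Psi_{b,L}(|y|)\leq\frac18$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\hat g=g_X+g_S$ on $X\times S^q$, and let $g=E^{2/N}\hat g$.

\smallskip
\noindent\emph{Step 1. The metric $g$ is $\ep$-negative.} On $\mathbb H^3\times S^q$ the metric
\begin{equation}\label{flat-model}
s^2\hat g=|dx|^2+ds^2+s^2g_S
\end{equation}
is flat. Hence so is $e^{2u_\gamma}\hat g$ for each $u_\gamma=\log(s\circ\gamma)$. The functions $u_\gamma$ are Busemann functions, so their first and second derivatives are uniformly bounded. Their gradients point to distinct points at infinity, so they are not all equal at any point. Lemma \ref{lem-sum} applies when $N\geq n+1/\ep$.

\smallskip
\noindent\emph{Step 2. The cusps $C_1$ and $C_2$.} With $r=1/s$, the metric $s^{-2}\hat g$ in a cusp is exactly the neck \eqref{neck}. By Lemma \ref{lem-cap}, its curvature is a positive multiple of a fixed element of $\K_0$. By \eqref{Fourier}, in $C_j$ for $j=1,2$ we have
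\[
g=c'e^{2\zeta}s^{-2}\hat g,\qquad\zeta=\frac2N\log\frac s{s_1}+o(1),
\]
where $s_1$ is arbitrary and $c'>0$ is a constant depending on $s_1$. On $\{s_1\leq s\leq2s_1\}$, the $C^2(\hat g)$ norm of $\zeta$ is at most $C/N+o(1)$ as $s_1\to\infty$, with $C$ an absolute constant.

Choose $N$ large, and then $s_1$ large. Multiply $\zeta$ by a fixed cutoff function of $s/s_1$, equal to $1$ for $s\leq s_1$ and to $0$ for $s\geq2s_1$. By \eqref{conformal} the new metric is still $\ep$-negative. For $s\geq2s_1$ it is a constant multiple of a neck.

Close $C_1\times S^q$ by Proposition \ref{prop-close}\,(1). Close $C_2\times S^q$ by Proposition \ref{prop-close}\,(2), using the meridian of the link. The part of the resulting manifold lying below a cross-section of $C_0$ is
\[
\big(T^2\times[0,1]\times S^q\big)\cup\big(T^2\times D^{q+1}\big).
\]
The two pieces are glued by the product of a diffeomorphism of tori and the identity of $S^q$. So this part is diffeomorphic to $(\R^2/\mathcal L)\times D^{q+1}$, compatibly with the cusp coordinates at its boundary. We may therefore identify the whole manifold with $(\R^2/\mathcal L)\times\R^{n-2}$, in such a way that for large $s$ the coordinate $y\in\R^{n-2}$ has length $s$ and direction given by the factor $S^q$.

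\smallskip
\noindent\emph{Step 3. The cusp $C_0$.} By \eqref{Fourier} and \eqref{flat-model}, for large $|y|$,
\[
g=\big(1+c_0|y|^{-b}+O(e^{-c|y|})\big)^{2/N}g_E .
\]
Take $N$ so large that $b\geq b_0(n,\ep/2)$. By Lemma \ref{lem-tail}, the metric $(1+c_0|y|^{-b})^{2/N}g_E$ is $\ep/2$-negative for large $|y|$. By \eqref{tail-lower} and \eqref{tail-size}, its scalar curvature is at most $-c''|y|^{-b-2}$ for some $c''>0$. An exponentially small perturbation of it is therefore $\ep$-negative far out.

So for large $L$ we may cut off the remainder $O(e^{-c|y|})$ on $\{L/4\leq|y|\leq L/2\}$. On $\{|y|\geq L/2\}$ replace $|y|^{-b}$ by $\Psi_{b,L}(|y|)$. These two functions agree for $|y|\leq L/2$, so the metric remains smooth. Lemma \ref{lem-tail} gives (1), and (2) holds for large $L$.
\end{proof}

\subsection{A compactly supported deformation}
We now wrap the plane $\{y=0\}$ around a large torus in $\R^n$.

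\begin{proposition}\label{prop-island}
Let $\ep>0$. There are $N\geq1$, $b\geq b_0(n,\ep)$, a compact neighborhood $K\subset B_1$ of the origin in $\R^n$, a function $0\leq\phi_0\in C_c^\infty(B_1)$, and a smooth metric $\bar g$ on $\R^n$, such that:
\begin{enumerate}
\item the metric $g_1=(1+\phi_0)^{2/N}\bar g$ is $\ep$-negative on $K$;
\item on $\R^n\setminus K$ we have $\bar g=g_E$ and $\phi_0\leq\frac18$, and $\phi_0$ is locally either zero or a tail of exponent $b$.
\end{enumerate}
In particular, $g_1$ is Euclidean outside a compact set, and its curvature lies in $\K_\ep\cup\{0\}$ everywhere.
\end{proposition}

\begin{proof}
Take $g_P$ from Proposition \ref{prop-periodic}, with $b\geq b_0(n,\ep)$. Let $\phi_0(y)\geq0$ be a smooth function equal to $c_0\Psi_{b,L}(|y|)$ for $|y|\geq L/2$. Write
\[
g_P=(1+\phi_0)^{2/N}(g_E+H).
\]
Then $H$ is $\mathcal L$-periodic and supported in $\{|y|\leq L/2\}$.

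Choose a smooth embedded torus in $\R^3\subset\R^n$. By uniformization it has a parametrization $\iota:\R^2/\mathcal L'\to\R^n$ with $\iota^*g_E=e^{2w}|dx|^2$. It has a global orthonormal normal frame $\nu_1,\cdots,\nu_{n-2}$.

For small $\varrho>0$, approximate a basis of $\mathcal L'$ by two vectors of $\varrho\mathcal L$. This gives linear maps $B_\varrho$ of $\R^2$, tending to the identity as $\varrho\to0$, such that
\[
\mathcal L_\varrho=(\varrho B_\varrho)^{-1}\mathcal L'\subset\mathcal L .
\]
With $x'=\varrho B_\varrho x$, define
\[
\Phi(x,y)=\varrho^{-1}\iota(x')+e^{w(x')}\sum_{\alpha}y_\alpha\nu_\alpha(x'),\qquad\Omega(x)=e^{2w(x')}.
\]
For small $\varrho$, the map $\Phi$ embeds $(\R^2/\mathcal L_\varrho)\times\{|y|\leq2L\}$ in $\R^n$. On this set, as $\varrho\to0$,
\begin{equation}\label{wrap}
\Omega^{-1}\Phi^*g_E\to g_E\ \text{ in }C^2,\qquad d\log\Omega\to0\ \text{ in }C^1,
\end{equation}
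uniformly.

Regard $(x,y)$ as coordinates on the image of $\Phi$. Define $\bar g=\Phi^*g_E+\Omega H$ there, and $\bar g=g_E$ elsewhere. Extend $\phi_0$ by zero, and let $K$ be the image of $\{|y|\leq3L/4\}$.

The curvature of $g_P$ on $\{|y|\leq3L/4\}$ ranges over a compact subset of $\K_\ep$. By \eqref{wrap}, statement (1) holds for small $\varrho$. Also by \eqref{wrap}, the function $\varsigma=|y|$ satisfies \eqref{tail-cond} for the flat metric $\Phi^*g_E$ on $\{3L/4\leq|y|\leq2L\}$. This gives (2).

Fix such a $\varrho$. A translation and a dilation put the origin in the interior of $K$, and put the image of $\Phi$ inside $B_1$. The last statement follows from Lemma \ref{lem-tail}.
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

\subsection{Proof of Theorem \ref{thm-main}}
We keep the notation of Proposition \ref{prop-island}. Fix $D\geq4$. Let $\phi_1\geq0$ be a smooth function on $\R^n$ equal to $\Psi_{b,2D}(|x|)$ outside $K$. It is supported in $\bar B_{2D}$, and is a positive tail on $B_{2D}\setminus K$.

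\smallskip
\noindent\emph{Step 1. Euclidean configurations.} A \emph{configuration} consists of a set $Z\subset\R^n$ and, for each $z\in Z$, a Euclidean isometry $\iota_z$ with $\iota_z(0)=z$. We require that distinct points of $Z$ are at distance at least $D$, and that every point of $\R^n$ is at distance at most $D$ from $Z$. For $\eta>0$ put
\begin{equation}\label{config}
g_Z=\Big(1+\sum_{z\in Z}(\phi_0+\eta\phi_1)\circ\iota_z^{-1}\Big)^{2/N}\Big(g_E+\sum_{z\in Z}(\iota_z)_*(\bar g-g_E)\Big).
\end{equation}
The balls $B_1(z)$ are disjoint, and each point lies in at most $5^n$ of the balls $\bar B_{2D}(z)$.

On $K$, the metric $\iota_z^*g_Z$ differs from $g_1$ by $O(\eta)$ in $C^2$, uniformly in the configuration. So $g_Z$ is $\ep$-negative on each $\iota_z(K)$ when $\eta$ is small.

Outside the sets $\iota_z(K)$, we have $g_Z=(1+\phi)^{2/N}g_E$, where $\phi$ is locally a finite sum of tails. Here $\phi>0$ by the covering property, and $\phi\leq\frac18+O(\eta)\leq\frac14$. By Lemma \ref{lem-tail}, $g_Z$ is $\ep$-negative there too.

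Fix such an $\eta$. Every sequence of configurations has a locally convergent subsequence, and translates of configurations are configurations. Hence the curvature operators of all the metrics $g_Z$, at all points, form a compact subset $\mathcal C$ of $\K_\ep$.

\smallskip
\noindent\emph{Step 2. Transplanting to $M$.} Let $g_0$ be a complete metric on $M$ with positive injectivity radius, whose curvature and each of its covariant derivatives are bounded. Any metric will do if $M$ is closed. In the noncompact case one exists by Greene \cite{Greene}.

For small $\varrho>0$ put $g^\varrho=\varrho^{-2}g_0$. Choose a maximal $D$-separated set $Z$ in $(M,g^\varrho)$. For $z\in Z$, let $\iota_z:B_{3D}\to M$ be a normal coordinate chart of $g^\varrho$ centered at $z$. Define a metric $\tilde g^\varrho$ on $M$ by \eqref{config}, replacing the first $g_E$ in the second factor by $g^\varrho$.

Take any $\varrho_j\to0$ and any points $x_j\in M$, and use normal coordinates of $g^{\varrho_j}$ at $x_j$. In these coordinates $g^{\varrho_j}\to g_E$ smoothly on compact sets. After passing to a subsequence, the nets and their charts converge to a configuration. So $\tilde g^{\varrho_j}$ converges smoothly near the origin to one of the metrics \eqref{config}.

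It follows that, for small $\varrho$, the curvature of $\tilde g^\varrho$ at every point lies in a fixed compact neighborhood of $\mathcal C$ inside $\K_\ep$. Thus $\tilde g^\varrho$ satisfies \eqref{main-ineq}, and its scalar curvature lies between two negative constants. With $D=4$, these constants depend only on $n$ and $\ep$. The metric is complete because it is uniformly equivalent to $g^\varrho$. A constant rescaling proves the first assertion.

\smallskip
\noindent\emph{Step 3. Approximation of distances.} Let $M$ be closed. Take $D$ large, and then $\eta$ so small that in addition $\eta\sum_z\phi_1\circ\iota_z^{-1}\leq1/D$. Outside the balls $B_1(z)$ we have
\[
g^\varrho\leq\tilde g^\varrho\leq(1+1/D)^2g^\varrho .
\]
Inside them $\tilde g^\varrho\leq C_0^2g^\varrho$, with $C_0$ independent of $D$ and of small $\varrho$. Distinct balls are at $g^\varrho$-distance at least $D-2$.

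Let $d$ and $\tilde d$ be the distances between two given points for $g^\varrho$ and $\tilde g^\varrho$. A minimizing geodesic of $g^\varrho$ meets at most $1+d/(D-2)$ balls, each in a set of length at most $2$. So
\[
\tilde d\leq(1+1/D)\,d+2C_0\Big(1+\frac d{D-2}\Big).
\]
Conversely, take a minimizing geodesic of $\tilde g^\varrho$. Successively replace the part between its first entry into a ball and its last exit from that ball by a segment of $g^\varrho$-length at most $2$. This gives
\[
d\leq\tilde d+2\Big(1+\frac{\tilde d}{D-2}\Big).
\]
So the distance functions of $\varrho^2\tilde g^\varrho$ and $g_0$ differ by at most $C(\varrho+D^{-1})$, where $C$ depends on $n$, $\ep$ and the diameter of $g_0$. Since \eqref{main-ineq} is scale invariant, the proof is complete. \qed

\subsection{Proofs of Theorems \ref{thm-dichotomy}--\ref{thm-prescribed}}
Since $R_g=2(n-1)\tr A_g$, an $\ep$-negative metric satisfies
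\begin{equation}\label{to-cone}
\lambda(-g^{-1}A_g)\in\Gamma_n^{2(n-1)\ep}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-dichotomy}]
Let $\Gamma$ be of type 2. By Lemma \ref{lem-cones} and \eqref{to-cone}, $\ep$-negative metrics are $\Gamma$-admissible when $\ep$ is small. So Proposition \ref{prop-island} gives (2), and Theorem \ref{thm-main} gives a complete admissible metric on every manifold.

Let $\Gamma$ be of type 1. A metric with $\lambda(-g^{-1}A_g)\in\bar\Gamma$ has $G_g\geq0$ by Lemma \ref{lem-cones}. So (2) fails by Proposition \ref{prop-rigid}. If $n=3$, an admissible metric has $G_g>0$, that is, negative sectional curvature. There is no such metric on $S^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pinching}]
With $\rho_i$ given by \eqref{ricci-eigen}, the inequalities $\rho_i>\delta\rho_j$ for all $i,j$ define an open, convex, symmetric cone of vectors $\lambda$, on which all $\rho_i$ are positive. The vector $\lambda=(0,\cdots,0,1)$ gives $\rho=(1,\cdots,1,n-1)$. So this cone is of type 2 when $\delta<\frac1{n-1}$, and Theorem \ref{thm-dichotomy} applies.

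For $\delta=\frac1{n-1}$, Proposition \ref{prop-obstruction} excludes $S^3$, and excludes the product of $S^2$ with a closed surface of genus two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-three}]
Average over $O(3)$. Since $0\notin C$, no element of $C$ has zero scalar curvature, and $C$ contains exactly one of $\pm\Id$.

Suppose $-\Id\in C$. In dimension three the Schouten tensor determines the curvature, so $C$ is the condition of $\Gamma$-admissibility for some cone $\Gamma$. If $\Gamma$ is of type 2, Theorem \ref{thm-dichotomy} gives case (4), and $C$ contains an operator with a vanishing sectional curvature. If $\Gamma$ is of type 1, all elements of $C$ have negative sectional curvature. A closed three-manifold of negative curvature is hyperbolic by geometrization \cite{Per}, and hyperbolic metrics have curvature in $C$. This is case (3).

Suppose $\Id\in C$. If all elements of $C$ have positive Ricci curvature, Hamilton's theorem \cite{Ham} gives case (1). Otherwise, some element has $Ric(\nu,\nu)\leq0$ for a unit vector $\nu$. Average it over the stabilizer of $\nu$ and add a nonnegative multiple of $\Id$. This shows that $C$ contains the curvature operator of $S^2\times\R$. By Hoelzel's theorem \cite{Hoe}, an open convex invariant cone containing this operator is stable under connected sums. So all manifolds in class (2) occur. No others do, by Perelman's classification of three-manifolds of positive scalar curvature \cite{Per}.
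\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-prescribed}]
We use the following special case of \cite[Theorems 1.10 and 1.19]{Yuan}, valid for $(f,\Gamma)$ as in the statement. If $M$ has a smooth complete $\Gamma$-admissible metric $g$ with $f(\lambda(-g^{-1}A_g))\geq\psi>0$, then some smooth complete admissible metric conformal to $g$ solves \eqref{main-equ}.

Take $g$ from Theorem \ref{thm-main} with $\ep$ small. By Lemma \ref{lem-cones}, \eqref{to-cone} and the homogeneity of $f$, there is $c>0$ with
\[
f(\lambda(-g^{-1}A_g))\geq c\,|R_g|\geq c .
\]
Since $\psi$ is bounded, a small constant multiple of $g$ satisfies the required inequality.
\end{proof}

\end{document}
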